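\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheor{rmk}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\tF}{\widetilde F}
\newcommand{\tC}{\widetilde C}
\renewcommand{\d}{\partial}

\begin{document}

\title{Homogenisation of $P(\phi)_2$ and $\Phi^4_3$\\ for general Markov generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
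\maketitle

\begin{abstract}
We solve the dynamical $P(\phi)_2$ and $\Phi^4_3$ models, globally in time, with the Laplacian replaced by any Markov generator whose heat kernel has the expected $L^2$ norm. No symmetry, regularity or off-diagonal bound is assumed. We prove that the nonlinear equation homogenises whenever the linear one does. For non-divergence form operators with random coefficients, homogenisation and renormalisation then fail to commute in general, and we identify every joint limit. We also obtain the scaling limits of both models on supercritical percolation clusters.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the equation
\begin{equation}\label{eq:main}
 \d_t\phi=\lL\phi-g\,\phi^{\diamond q}+\xi
\end{equation}
in an irregular medium. Here $q\ge3$ is odd, $\xi$ is a Gaussian noise no rougher than space-time white noise, and the power has to be renormalised. Chen and Xu \cite{CX23} took $\lL=\mathrm{div}(a(\cdot/\eps)\nabla)$ in two dimensions, with $a$ periodic, symmetric and H\"older continuous, and proved that homogenisation commutes with renormalisation. They raised three further problems: operators that are not in divergence form, random coefficients, and failure of commutation.

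We treat all three, in dimensions two and three, by showing that the structure of $\lL$ plays no role in the nonlinear problem. The operator will enter only through the fundamental solution $p$ of $\d_t-\lL$. Let $(M,{\rm d}x)$ be a standard probability space, let $\xi_0$ be white noise on $\R\times M$, and write $z=(t,x)$.

\begin{assumption}\label{as:main}
Fix $\Lambda\ge1$ and a number $d$ such that either
\[
 \mathrm{(W)}\quad 2<d<2+\tfrac{2}{q-1}\;,\qquad\text{or}\qquad
 \mathrm{(N)}\quad q=3\ \text{ and }\ 3<d<\tfrac{16}{5}\;.
\]
Put $\beta=(d-2)/4$. The data $\fD=(p,g,S,v)$ are deterministic, measurable, and satisfy the following.
\begin{enumerate}
\item The operators $P_{t,s}$, $s<t$, have kernels $p(t,x;s,y)\ge0$ which satisfy the Chapman--Kolmogorov equation and, for all $s>0$,
\begin{equation}\label{eq:L2}
 \int p(t,x;t-s,y)\dd y\le1\;,\qquad
 \int p(t,x;t-s,y)^2\dd y\le\Lambda s^{-d/2}e^{-s/\Lambda}\;.
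\end{equation}
\item The coupling satisfies $\Lambda^{-1}\le g(z)\le\Lambda$.
\item The noise is $\xi=S\xi_0$, where $S$ is an operator on $L^2(M)$ of norm at most $\Lambda$.
\item The free evolution $v$ of the initial condition satisfies $v(t)=P_{t,s}v(s)$ and $\|v(t)\|_\infty\le\Lambda(t\wedge1)^{-\beta}$ for $0<s<t$.
\end{enumerate}
\end{assumption}

Up to a change of $\Lambda$, the assumption becomes weaker as $d$ increases. Thus (W) covers two-dimensional operators with every $q$, and (N) covers three-dimensional ones. The exponential factor in \eqref{eq:L2} can always be produced by a mass term.

Set $p(z,z')=0$ for $t\le t'$, and write $Gf(z)=\int p(z,z')f(z')\dd z'$ and $(\pP_sf)(t)=P_{t,t-s}f(t-s)$. The two-sided linear solution is $X=G\xi$. The linear solution with our initial condition is $\psi=v+G(\one_{t>0}\xi)$, extended by zero to $t\le0$.

Call the data \emph{regular} if $v$ is bounded and $S$ maps $L^2$ boundedly into $L^\infty$. Mollified noises and finite lattices are the main examples. For regular data let $\cC(z,z')=\E X(z)X(z')$ and
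\begin{equation}\label{eq:counter}
 C(z)=\cC(z,z)\;,\qquad
 \tC(z)=\begin{cases}0&\text{in case (W),}\\[2pt]
 18\int p(z,z')g(z')\cC(z,z')^2\dd z'&\text{in case (N).}\end{cases}
\end{equation}
With $H_q(\cdot\,;C)$ the Hermite polynomial of variance $C$, equation \eqref{eq:main} then means $\phi=\psi+u$, where
\begin{equation}\label{eq:u}
 u=G\big(\one_{t>0}V(\psi+u)\big)\;,\qquad
 V(\phi)=-g\,\big(H_q(\phi;C)+\tC\phi\big)\;.
\end{equation}
For general data and $\delta\in(0,1]$, let $u^{(\delta)}$ solve \eqref{eq:u} with $X$, $\psi$ and $\one_{t>0}$ replaced by $\pP_\delta X$, $\pP_\delta\psi$ and $\one_{t>\delta}$.

Finally, let $\fD_n$ and $\fD$ satisfy Assumption~\ref{as:main} on the same space and with the same constants. We write $\fD_n\to\fD$ if the \emph{linear} problems converge, in the following sense.
\begin{itemize}
\item[(L1)] $G_nf\to Gf$ and $G_n(g_nf)\to G(gf)$ in $L^2_{\rm loc}(\R;L^2(M))$, for every bounded $f$ with bounded support in time.
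\item[(L2)] For each $\delta>0$, $\pP^n_\delta X_n\to\pP_\delta X$ and $\pP^n_\delta\psi_n\to\pP_\delta\psi$ in law in the same space.
\end{itemize}

\begin{thm}\label{th:main}
Let $T>0$ and $1\le r<\infty$.
\begin{enumerate}
\item[(i)] The functions $u^{(\delta)}$ exist for all times and have a limit $u$ with
\[
 \sup_{\fD}\E\|u\|^r_{L^\infty([0,T]\times M)}<\infty\;,\qquad
 \lim_{\delta\to0}\sup_{\fD}\E\|u^{(\delta)}-u\|^r_{L^\infty([0,T]\times M)}=0\;.
\]
The suprema run over all spaces and data with given $q,d,\Lambda$. For regular data, $u$ is the solution of \eqref{eq:u}.
\item[(ii)] If $\fD_n\to\fD$, then $(\psi_n,u_n)\to(\psi,u)$ in law. Here $u_n$ takes values in $L^r([0,T]\times M)$, and $\psi_n$ is tested against any finite family of bounded functions on $[0,T]\times M$.
\end{enumerate}
\end{thm}

We call $\phi=\psi+u$ the solution of \eqref{eq:main}, and convergence of solutions is always meant as in (ii). By (ii), $\phi$ is the limit along any sequence of regular data converging to $\fD$. For the Laplacian, \eqref{eq:counter} gives the usual counterterms, so $\phi$ is the usual solution \cite{DPD03,Hai14}.

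We give two applications. In both, the spatial dimension is $d_0=2$ with any odd $q\ge3$, or $d_0=3$ with $q=3$. We take $g=1$ and a fixed bounded continuous initial condition.

Let $\dD\subset\R^{d_0}$ be a bounded smooth domain of unit volume. Let $a$ be a stationary ergodic field of symmetric, uniformly elliptic matrices with locally H\"older realisations, independent of $\xi_0$. Consider
\[
 \lL_\eps=a(\cdot/\eps):\nabla^2-1
\]
with Dirichlet boundary condition. Write $\langle\cdot\rangle$ for the average over the environment. The invariant density $\fm>0$ is the stationary solution of $\d_i\d_j(a_{ij}\fm)=0$ with $\langle\fm\rangle=1$, and the homogenised matrix is $\widehat a=\langle\fm a\rangle$ \cite{PV82}. Let $\Theta_\delta$ be an even, non-negative, compactly supported mollifier at scale $\delta$, and let $S_\delta f=\one_\dD\,\Theta_\delta*(\one_\dD f)$ and $S_0=\mathrm{id}$. Let $\phi_{\eps,\delta}$ be the solution with operator $\lL_\eps$ and noise $S_\delta\xi_0$.

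\begin{thm}\label{th:nondiv}
If $d_0=3$, assume that $\langle\fm^r+\fm^{-r}\rangle<\infty$ for some $r>60$. For almost every environment the following holds. If $(\eps,\delta)\to0$ and $\delta/\eps\to\lambda\in[0,\infty]$, then $\phi_{\eps,\delta}$ converges to the solution of
\[
 \d_t\phi=(\widehat a:\nabla^2-1)\phi-\phi^{\diamond q}+\varsigma(\lambda)\,\xi_0\;,
 \qquad \varsigma(\lambda)^2=\big\langle(\Theta_\lambda*\fm)^2\big\rangle\;,
\]
where $\varsigma(0)^2=\langle\fm^2\rangle$ and $\varsigma(\infty)=1$. Sending $\delta\to0$ first gives $\lambda=0$, and sending $\eps\to0$ first gives $\lambda=\infty$. Different values of $\varsigma$ give mutually singular laws. In particular, the two limits commute if and only if $\d_i\d_ja_{ij}=0$.
\end{thm}

No moment or mixing condition is needed in two dimensions. The condition in three dimensions holds for periodic $a$, since $\fm$ is then continuous and positive.

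For the second application, let $\dD=(0,1)^{d_0}$ and $\eps^{-1}\in\mathbf N$. Let $M_\eps$ be the part in $\dD$ of the infinite cluster of supercritical bond percolation on $\mathbf Z^{d_0}$, rescaled by $\eps$. Give it the probability measure $m_\eps$ proportional to the degree. Let $\Delta_\eps$ be $\eps^{-2}$ times the generator of the rate one simple random walk on the cluster, killed on leaving $\dD$.

\begin{thm}\label{th:perc}
Let $B_x$ be independent Brownian motions, and let $C_\eps,\tC_\eps$ be given by \eqref{eq:counter}. For almost every cluster, the solution of
\[
 {\rm d}\phi(x)=\big((\Delta_\eps-1)\phi-H_q(\phi;C_\eps)-\tC_\eps\phi\big)(x)\dd t+m_\eps(x)^{-1/2}\dd B_x\;,\qquad x\in M_\eps\;,
\]
converges to the solution of \eqref{eq:main} on $\dD$ with white noise, Dirichlet boundary condition and $\lL=\frac{\sigma^2}2\Delta-1$. Here $\sigma^2$ is the diffusivity of the walk.
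\end{thm}

Earlier homogenisation results for singular equations concern, as far as we know, periodic operators in divergence form with at least H\"older coefficients. Besides \cite{CX23}, Hairer and Singh treated $\phi^4_2$ \cite{HS23}, and later $\Phi^4_3$ and the generalised parabolic Anderson model \cite{HS25}, by lifting two-scale expansions to regularity structures. The latter model was also studied in \cite{CFX24}. An operator-dependent paracontrolled calculus was developed in \cite{CX24}. Noise enhancement by non-divergence form operators was found by Hairer and Kelly \cite{HK12} in one dimension, where there is no renormalisation. For the free field on percolation clusters, see \cite{ASS25}. Solution theories for a fixed inhomogeneous operator use regular coefficients \cite{BSS25}, gradient bounds for the heat kernel \cite{BB16}, or, in the Da Prato--Debussche regime, symmetry and H\"older continuous sub-Gaussian kernels \cite{CY26}.

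Our proof uses Duch's flow equation \cite{Duc21}. The effective force, the remainder equation and the idea of treating the initial time as a boundary layer come from that work. Applying the maximum principle at a small, noise-dependent scale follows \cite{MW20,DGR23}; see also \cite{CG25}. What is missing in our setting is any form of Taylor expansion or Schauder estimate. We replace these by an entropy inequality, Lemma~\ref{lem:entropy}, which says that the heat kernel is almost Lipschitz \emph{on average along the Markov process}. It is in the spirit of Nash \cite{Nas58} and of the entropy method for random walks \cite{BDKY15}. This much regularity just fails to multiply the Wick square in three dimensions. We close the gap using the decorrelation of the noise in time.

\begin{rmk}
For $\lL=\mathrm{div}(a\nabla)+b\cdot\nabla-1$, with $a(t,x)$ measurable and uniformly elliptic and $b(t,x)$ bounded and divergence free, Nash's argument gives \eqref{eq:L2} with a constant independent of $b$. The bounds in Theorem~\ref{th:main} are therefore uniform over all such flows.

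As in \cite{CX23}, our counterterms are functions determined by the linear problem. We do not split them into explicit local parts as in \cite{HS23,HS25}, and we give no rates. The value $16/5$ is a limit of the proof, and we do not claim that it is sharp.
\end{rmk}

\subsection*{Organisation of the article}

Section~\ref{sec:stationary} bounds the stochastic objects built from the two-sided noise. Section~\ref{sec:remainder} proves part (i) of Theorem~\ref{th:main}. Section~\ref{sec:convergence} proves part (ii) and the two applications. The appendix contains the entropy inequality and a maximum principle, and is independent of the rest.

\subsection*{Notations}

The letters $\mu,\nu,\tau$ denote time scales in $(0,1]$, and $\kappa>0$ is arbitrarily small. Unless stated otherwise, implicit constants depend on $q,d,\Lambda,T,\kappa$ and on the indices involved, but not on the data, the scales or $\delta$.

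For a signed measure $\rho$ on $[0,\infty)$, or its density, let $\pP[\rho]=\int\pP_s\,\rho({\rm d}s)$, with $\pP_0=\mathrm{id}$. Then $\pP[\rho]\pP[\rho']=\pP[\rho*\rho']$. If $\rho$ is a probability measure with mean at most $\mu$, we call $\pP[\rho]$ an \emph{average of scale $\mu$}. Fix a smooth non-increasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and set
\[
 R_\mu=\pP[\mu^{-1}e^{-s/\mu}]\;,\quad K_\mu=R_\mu^3\;,\quad
 G_\mu=\pP[\chi(s/\mu)]\;,\quad J_\mu=\pP[-\mu^{-1}\chi'(s/\mu)]\;,
\]
and $\dot G_\mu=\d_\mu G_\mu$. The kernel of $K_\mu$ is $k_\mu(z,z')=\eta_\mu(t-t')p(z,z')$, where $\eta_\mu(s)=s^2e^{-s/\mu}/(2\mu^3)$.

A \emph{slice} is an operator $\pP[\mu^{-1}\eta(s/\mu)]$ with $\eta$ smooth and supported in $[1,2]$. Every slice is $R_\mu$ times another slice. The operators $J_\mu$, $\mu\d_\mu J_\mu$ and $\dot G_\mu$ are slices, and
\begin{equation}\label{eq:identities}
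 G=G_\mu+J_\mu G\;,\qquad -\mu\d_\mu J_\mu=(1-R_\mu)\widetilde J_\mu\;,
\end{equation}
where $\widetilde J_\mu$ is the slice with $R_\mu\widetilde J_\mu=\dot G_\mu$. For $\nu\le\mu$ we have
\begin{equation}\label{eq:U}
 K_\mu=UK_\nu\;,\qquad U=\big(\tfrac\nu\mu+(1-\tfrac\nu\mu)R_\mu\big)^3\;.
\end{equation}
If $\zeta$ is integrable and supported in $(-\infty,t]$, and $(1-\nu\d)^n\zeta$ is a finite measure, then
\begin{equation}\label{eq:ibp}
 \int\zeta(s)P_{t,s}f(s)\dd s=\int P_{t,s}(R_\nu^nf)(s)\,\big((1-\nu\d)^n\zeta\big)({\rm d}s)\;.
\end{equation}
All of these are identities between measures on the line. They need no continuity of $\pP_s$ at $s=0$.

Jensen's inequality gives $|K_\mu W|^r\le K_\mu|W|^r$. Cauchy--Schwarz and \eqref{eq:L2} bound this on $[0,T]\times M$ by a constant times $\mu^{-2}(\int_{t'<T}e^{t'}|W|^{2r}\dd z')^{1/2}$. Taking $r$ large, we obtain
\begin{equation}\label{eq:sup}
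 \big\|\,\|K_\mu W\|_{L^\infty([0,T]\times M)}\big\|_{L^r(\Omega)}\lesssim\mu^{-\kappa}\sup_z\|W(z)\|_{L^{2r}(\Omega)}\;,\qquad r\ge2/\kappa\;.
\end{equation}

\section{The stationary part}\label{sec:stationary}

In this section and the next, either $\delta\in(0,1]$, or $\delta=0$ and the data are regular. We write $\xi,X,\psi$ for $\pP_\delta\xi,\pP_\delta X,\pP_\delta\psi$. Thus $\xi$ is white in time and has a bounded spatial covariance.

Assign order $0$ to $\xi$, order $1$ to the Hermite term of $V$, and order $2$ to the term containing $\tC$. The effective force $F_\mu=\sum_{k\ge0}F_\mu^{(k)}$ is defined, order by order, by
\begin{equation}\label{eq:F}
 F_\mu(\varphi)=\xi+V\big(\varphi+G_\mu F_\mu(\varphi)\big)\;.
\end{equation}
Each $F^{(k)}_\mu$ is an odd polynomial in $(\varphi,\xi)$ of degree at most $k(q-1)+1$. At time $t$ it depends only on their values during $[t-2k\mu,t]$. For $k\ge1$ it tends, as $\mu\to0$, to the term of order $k$ in $V$. We write $F^{(k)}_\mu(\varphi)=\sum_mF^{(k,m)}_\mu(\varphi,\dots,\varphi)$, with $F^{(k,m)}_\mu$ symmetric and $m$-linear.

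Differentiating \eqref{eq:F} shows that $\d_\mu F_\mu$ and $DF_\mu[\dot G_\mu F_\mu]$ solve the same triangular linear system. Hence
\begin{equation}\label{eq:flow}
 \d_\mu F^{(k)}_\mu=\sum_{l=1}^{k}DF^{(l)}_\mu\big[\dot G_\mu F^{(k-l)}_\mu\big]\;.
\end{equation}

Let $A$ be a random $m$-linear operator with kernel $A(z;z_1,\dots,z_m)$. Let $|A|$ be the deterministic operator with kernel $\|A(z;z_1,\dots,z_m)\|_{L^2(\Omega)}$, and put $\|A\|=\sup_z|A|(1,\dots,1)(z)$. For $m=0$ this reads $\|A\|=\sup_z\|A(z)\|_{L^2(\Omega)}$.

We also need to express that $A$ is local, although $M$ has no metric. Let $\|A\|_\mu$ be the infimum of those $c$ for which, for each of the $m$ arguments, there is an average $Q$ of scale $\mu$ with
\begin{equation}\label{eq:local}
 |A|(1,\dots,w,\dots,1)\le c\,(Qw^2)^{1/2}\qquad\text{for all }w\ge0\;.
\end{equation}
For $m=0$ let $\|A\|_\mu=\|A\|$. The triangle inequality follows from concavity of the square root. Allowing averages of scale $O(\mu)$ gives an equivalent norm, as one sees by mixing $Q$ with the identity. Set
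\[
 N_\mu(A)=\|K_\mu A(K_\mu\cdot,\dots,K_\mu\cdot)\|\;,\qquad
 N^*_\mu(A)=\|K_\mu A(K_\mu\cdot,\dots,K_\mu\cdot)\|_\mu\;,
\]
so that $N_\mu\le N_\mu^*$. For $\nu\le\mu$ and operators in a fixed finite sum of Wiener chaoses,
\begin{equation}\label{eq:rules}
 N_\mu(A)\lesssim N_\nu(A)\;,\qquad
 N_\mu\big(A(\dots,\dot G_\mu B(\dots))\big)\lesssim N_\mu(A)N_\mu(B)\;,
\end{equation}
and the same holds for $N^*$. The first bound follows from \eqref{eq:U}. For the second, write $\dot G_\mu$ as $K_\mu^2$ times a slice, and use H\"older's inequality and hypercontractivity on the kernels. For $N^*$ one also uses that averages compose, and that $Qw\le(Qw^2)^{1/2}$.

The expected size of $F^{(k,m)}_\mu$ is $\mu^{\varrho(k,m)}$, where
\[
 \varrho(k,m)=k-1-\big(k(q-1)+1-m\big)\beta\;.
\]
This section proves the following bounds.

\begin{thm}\label{th:stationary}
For all $k,m\ge0$,
\[
 N_\mu(F_\mu^{(k,m)})+\mu N_\mu(\d_\mu F_\mu^{(k,m)})\lesssim\mu^{\varrho(k,m)-\kappa}\;.
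\]
If $F$ is replaced by the difference of the effective forces for two parameters $\delta,\delta'$, then for each fixed $\mu$ the left hand side tends to $0$ as $\delta\vee\delta'\to0$, uniformly in the data.
\end{thm}

Let $X_\mu=G_\mu\xi$, let $\cC_\mu$ be its covariance, and put $D_\mu(z)=C(z)-\cC_\mu(z,z)$. By \eqref{eq:L2} and Cauchy--Schwarz, the covariances at time lag $s$ are bounded by a multiple of $\int_0^\infty r^{-d/4}(r+s)^{-d/4}\dd r$. Only the range $r+s\ge\mu$ contributes to $\cC-\cC_\mu$. Since $d/2=1+2\beta$, this gives
\begin{equation}\label{eq:cov}
 |\cC(z,z')|+|\cC_\mu(z,z')|\lesssim|t-t'|^{-2\beta}\;,\qquad |\cC-\cC_\mu|+|D_\mu|\lesssim\mu^{-2\beta}\;.
\end{equation}
We write $X_\mu^{\diamond j}$ for the Wick powers of $X_\mu$ with respect to its own variance.

\begin{lem}\label{lem:wick}
If $\omega$ is deterministic, $|\omega|\le1$ and $1\le j\le q$, then $\|K_\tau(\omega X_\mu^{\diamond j})\|\lesssim\tau^{-j\beta}$.
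\end{lem}
\begin{proof}
Evaluate at $z_0=(t_0,x_0)$. Since $S$ is bounded, it suffices to bound the $L^2$ norm of
\[
 (z_1,\dots,z_j)\mapsto\int\eta_\tau(t_0-t)\,p(z_0,z)\prod_{i=1}^jp(z,z_i)\dd z
\]
on the set $t_1<\dots<t_j$. Fix all the times. The squared $L^2(M^j)$ norm of $\int p(z_0,z)\prod_ip(z,z_i)\dd x$ equals
\[
 \iint p(z_0;t,x)\,p(z_0;t,x')\prod_{i=1}^j\big(p(t,x;t_i,\cdot),p(t,x';t_i,\cdot)\big)_{L^2}\dd x\dd x'\;.
\]
Bound the first $j-1$ inner products by \eqref{eq:L2}, and integrate the last one by Chapman--Kolmogorov. The result is at most a constant times $(t_0-t_j)^{-d/2}\prod_{i<j}(t-t_i)^{-d/2}$.

Now integrate over $t_1,\dots,t_{j-1}<t_j$, and use Minkowski's inequality for the integral in $t$. With $r=t_0-t_j$, the variance is bounded by
\begin{align*}
 \int_0^\infty r^{-1-2\beta}\Big(\int_0^r\eta_\tau(r-s)s^{-(j-1)\beta}\dd s\Big)^2\dd r
 &\lesssim\int_0^\infty r^{-1-2j\beta}\Big(1\wedge\frac r\tau\Big)^2\dd r\;.
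\end{align*}
This is of order $\tau^{-2j\beta}$, because $0<j\beta\le q\beta<1$.
\end{proof}

\begin{lem}\label{lem:clt}
Let $W$ be a centred field whose restrictions to sets of times at distance more than $\ell\nu$ are independent. Then $\|K_\mu W\|\lesssim_\ell(\nu/\mu)^{1/2}\|K_\nu W\|$ for $\nu\le\mu$.
\end{lem}
\begin{proof}
Split the time integral defining $K_\mu W(z)$ by a smooth partition of unity at scale $\nu$. By \eqref{eq:ibp}, the $i$-th piece has $L^2(\Omega)$ norm at most a constant times $(\nu/\mu)e^{-i\nu/(2\mu)}\|K_\nu W\|$. Each piece is orthogonal to all but $O(\ell)$ of the others, so we may sum the squares.
\end{proof}

The next lemma replaces the multiplication theorem for H\"older spaces. Its proof uses the function $\sh_\mu$ defined in Appendix~\ref{app}.

\begin{lem}\label{lem:product}
Let $W$ be a field with $\|W\|<\infty$ and $\|K_\tau W\|\le\tau^{-b}$ for all $\tau\le\mu$. Let $A(\varphi_1,\dots,\varphi_m)=W\varphi_1\cdots\varphi_m$. Then $N^*_\mu(A)\lesssim\mu^{-b-\kappa}$ in each of the following cases:
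\begin{enumerate}
\item[(a)] $0\le b<1/2$;
\item[(b)] $m=1$, $1/2<b<1$, and $|\E W(z)W(z')|\le|t-t'|^{-2b}$.
\end{enumerate}
\end{lem}
\begin{proof}
We drop the index $\mu$ from $K_\mu$, $k_\mu$ and $\sh_\mu$. Let $Q$ be an average of scale $O(\nu)$ with $\nu\le\mu$, let $W'$ be a field, and put $\varphi=\prod_iKw_i$. Then
\begin{equation}\label{eq:comm}
 K\big[\varphi\,(1-Q)W'\big]=K(1-Q)[\varphi W']+K\int Q(\cdot,{\rm d}z')\,W'(z')\big(\varphi(z')-\varphi(\cdot)\big)\;.
\end{equation}
We estimate both terms in $\|\cdot\|_\mu$, as operators acting on $w_1,\dots,w_m$.

The measure defining $K(1-Q)$ has total variation $O(\nu/\mu)$ and first absolute moment $O(\nu)$. So the first term has norm $O(\|W'\|\nu/\mu)$. For the second, telescoping and \eqref{eq:hell} give
\[
 \int\Big|\prod_ik(z',z_i)-\prod_ik(z,z_i)\Big|\,w(z_1)\dd z_1\cdots{\rm d}z_m
 \lesssim\sh(z,z')\big(Kw^2(z)+Kw^2(z')\big)^{1/2}\;.
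\]
Integrate this against $k(z_0,z)\dd z\,Q(z,{\rm d}z')$. By Cauchy--Schwarz and Lemma~\ref{lem:entropy}, the result is at most a constant times $\mu^{-\kappa}(\nu/\mu)^{1/2}\big((K^2+KQK)w^2\big)^{1/2}(z_0)$. Hence the norm of \eqref{eq:comm} is
\begin{equation}\label{eq:half}
 O\big(\mu^{-\kappa}(\nu/\mu)^{1/2}\|W'\|\big)\;.
\end{equation}

By \eqref{eq:identities},
\begin{equation}\label{eq:decomp}
 W=J_\mu W+(1-J_\tau)W+\int_\tau^\mu(1-R_\nu)\widetilde J_\nu W\,\frac{{\rm d}\nu}\nu\;.
\end{equation}
The first term contributes $O(\mu^{-b})$. By \eqref{eq:half}, the contribution of the second vanishes as $\tau\to0$. In the third we have $\|\widetilde J_\nu W\|\lesssim\nu^{-b}$, and integrating \eqref{eq:half} proves (a).

For (b), put $W'=\nu^b\widetilde J_\nu W$. The hypotheses give $|\E W'(z)W'(z')|\lesssim(1+|t-t'|/\nu)^{-2b}$, and this function of $t-t'$ has integral $O(\nu)$. Let $B(z_0,z_1)$ be the kernel of the second term of \eqref{eq:comm} with $Q=R_\nu$. Writing $f=k(\cdot,z_1)$, Young's inequality gives
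\[
 \E B(z_0,z_1)^2\lesssim\nu\int\Big(\iint k(z_0,z)R_\nu(z,z')\,|f(z')-f(z)|\dd z\dd x'\Big)^2\dd t'\;.
\]
By Chapman--Kolmogorov we have, for every $t'$,
\[
 \iint k(z_0,z)R_\nu(z,z')\big(f(z)+f(z')\big)\dd z\dd x'
 \lesssim\mu^{-2}e^{-\frac{t_0-t_1}{4\mu}}p(z_0,z_1)\lesssim\mu^{-1}R_{4\mu}(z_0,z_1)\;.
\]
Cauchy--Schwarz in the inner integral therefore yields
\[
 \E B(z_0,z_1)^2\lesssim\frac\nu\mu\,R_{4\mu}(z_0,z_1)\iint k(z_0,z)R_\nu(z,z')\frac{(f(z')-f(z))^2}{f(z)+f(z')}\dd z\dd z'\;.
\]
Take the square root and integrate against $w(z_1)$. Cauchy--Schwarz and Lemma~\ref{lem:entropy} give $|B|w\lesssim\mu^{-\kappa}(\nu/\mu)(R_{4\mu}w^2)^{1/2}$. So the exponent $1/2$ in \eqref{eq:half} improves to $1$, and the integral in \eqref{eq:decomp} converges for $b<1$.
\end{proof}

\begin{lem}\label{lem:loc}
Let $A$ be linear, let $\nu\le\mu$, and let $L$ be multiplication by the field $K_\nu AK_\nu1$. Then $N_\mu(A-L)\lesssim\mu^{-\kappa}(\nu/\mu)^{1/2}N^*_\nu(A)$.
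\end{lem}
\begin{proof}
Let $B=K_\nu AK_\nu$, and suppose that $B$ satisfies \eqref{eq:local} with $c=1$ and an average $Q$ of scale $\nu$. By \eqref{eq:U}, $K_\mu AK_\mu=UBU$ differs from $K_\mu BK_\mu$ by $O(\nu/\mu)$ in $\|\cdot\|$. By \eqref{eq:hell}, and \eqref{eq:local} applied at $z$ with $w=\sh_\mu(z,\cdot)$,
\[
 \|K_\mu(B-L)K_\mu\|\lesssim\sup K_\mu\!\int|B|(\cdot,z')\sh_\mu(\cdot,z')\dd z'
 \le\sup\Big(K_\mu\!\int Q(\cdot,{\rm d}z')\sh_\mu(\cdot,z')^2\Big)^{1/2}.
\]
Lemma~\ref{lem:entropy} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stationary}]
We use induction, upwards in $k$ and, for fixed $k$, downwards in $m$. We prove the bound with $N^*_\mu$ in place of $N_\mu$ when $k\le1$, and when $k=2$ and $m\ge2$. For $k=0$, \eqref{eq:L2} gives $\|K_\mu\xi\|\lesssim\mu^{-1-\beta}$.

The $m$-linear part of the right hand side of \eqref{eq:flow} involves only lower orders and $F^{(k,m+1)}$. Moreover $\varrho(l,i+1)+\varrho(k-l,m-i)=\varrho(k,m)-1$. So \eqref{eq:rules} and the induction hypothesis give
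\begin{equation}\label{eq:source}
 N_\nu(\d_\nu F^{(k,m)}_\nu)\lesssim\nu^{\varrho(k,m)-1-\kappa}\;,
\end{equation}
and this holds with $N_\nu^*$ if $k=2$ and $m\ge1$. It remains to bound $F^{(k,m)}_\mu$ itself.

\medskip\noindent\textit{Step 1: $k=1$.}
We have
\[
 F^{(1)}_\mu(\varphi)=-gH_q(X_\mu+\varphi;C)=-g\sum_{j=0}^q\binom qjX_\mu^{\diamond j}H_{q-j}(\varphi;D_\mu)\;.
\]
By \eqref{eq:cov}, $F^{(1,m)}_\mu$ is multiplication by a sum of fields $\omega X_\mu^{\diamond j}$, with $j\le q-m$ and $\omega$ deterministic of size $O(\mu^{-(q-m-j)\beta})$. For $m=0$, Lemma~\ref{lem:wick} gives the claim. For $m\ge1$, combine it with Lemma~\ref{lem:product} for $b=j\beta$. Case (a) applies except when $j=2$ under (N). Then $m=1$ and $1/2<b<3/5$, and case (b) applies by \eqref{eq:cov}.

\medskip\noindent\textit{Step 2: $k\ge2$, except $(k,m)=(2,1)$ under {\rm(N)}.}
Here $F^{(k,m)}_\mu=\int_0^\mu\d_\nu F_\nu^{(k,m)}\dd\nu$. If $m\ge1$, then $\varrho(k,m)>0$. Indeed, under (W) we have $\varrho(2,1)=1-2(q-1)\beta>0$, and under (N) we have $\varrho(2,2)=1-3\beta>0$ and $\varrho(3,1)=2-6\beta>0$. So we can integrate \eqref{eq:source}, using \eqref{eq:rules}.

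If $m=0$, then $\d_\nu F^{(k,0)}_\nu$ is odd in $\xi$, hence centred. Lemma~\ref{lem:clt} gains a factor $(\nu/\mu)^{1/2}$. This suffices, because $\varrho(k,0)\ge1-(2q-1)\beta>-1/2$.

\medskip\noindent\textit{Step 3: $(k,m)=(2,1)$ under {\rm(N)}.}
Now $\varrho:=\varrho(2,1)=1-4\beta\in(-1/5,0)$, and
\[
 F^{(2)}_\mu(\varphi)=3gH_2(X_\mu+\varphi;C)\,G_\mu\big[gH_3(X_\mu+\varphi;C)\big]-g\tC\,(X_\mu+\varphi)\;.
\]
Write $\chi$ for $\chi((t-t')/\mu)$, and use primes for evaluation at $z'$. Wick's formula and \eqref{eq:counter} give
\begin{align*}
 \E F_\mu^{(2,1)}\varphi={}&18g\int\chi\,p\,g'\,\cC_\mu^2\,(\varphi'-\varphi)\dd z'
 +18g\varphi\int p\,g'\,(\chi\cC_\mu^2-\cC^2)\dd z'\\
 &+9gD_\mu G_\mu(gD_\mu\varphi)-18g\varphi\int\chi\,p\,g'D_\mu'\,\cC_\mu\dd z'\;.
\end{align*}
By \eqref{eq:cov}, \eqref{eq:hell} and Lemma~\ref{lem:entropy}, the first term has $N_\mu$-norm at most a constant times
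\[
 \mu^{-\kappa}\int_0^{2\mu}s^{-4\beta}(s/\mu)^{1/2}\dd s\lesssim\mu^{\varrho-\kappa}\;.
\]
The other three are bounded by $\mu^{-2\beta}\int_0^{2\mu}s^{-2\beta}\dd s+\int_\mu^\infty s^{-4\beta}\dd s\lesssim\mu^\varrho$.

The centred part of $F^{(2,1)}_\mu$ is $\int_0^\mu A_\nu\dd\nu$, where $A_\nu$ is the centred part of $\d_\nu F^{(2,1)}_\nu$. We have $N^*_\nu(A_\nu)\lesssim\nu^{\varrho-1-\kappa}$ by \eqref{eq:source}. Let $L_\nu=K_\nu A_\nu K_\nu1$. Lemma~\ref{lem:clt}, applied to $A_\nu K_\nu1$, gives
\[
 \|K_\tau L_\nu\|\lesssim\nu^{\varrho-1-\kappa}\big(1\wedge(\nu/\tau)^{1/2}\big)\le\nu^{\varrho-1-\kappa}(\nu/\tau)^{1/3}\;.
\]
Apply Lemma~\ref{lem:product}(a) to $L_\nu$ and Lemma~\ref{lem:loc} to $A_\nu-L_\nu$. We obtain $N_\mu(A_\nu)\lesssim\mu^{-\kappa}(\nu/\mu)^{1/3}\nu^{\varrho-1-\kappa}$, whose integral over $\nu\le\mu$ is $O(\mu^{\varrho-2\kappa})$.

\medskip\noindent\textit{Step 4: differences.}
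All limits in this step are uniform in the data. In terms of the original noise, $X_\mu=\pP[\one_{s>\delta}\chi((s-\delta)/\mu)]S\xi_0$ and $X=\pP[\one_{s>\delta}]S\xi_0$. So $\delta$ enters only through bounded functions of the time lag, which converge pointwise as $\delta\to0$. The same is true for $K_\mu\xi$.

Apply dominated convergence to the time integrals that prove \eqref{eq:cov} and Lemma~\ref{lem:wick}. For fixed scales, the differences of $D_\mu$ and of $K_\tau(\omega X_\mu^{\diamond j})$ tend to zero. So do those of $\cC$ and $\cC_\mu$ at each fixed positive lag, and hence that of $\E F^{(2,1)}_\mu$.

Every other bound above is an integral over scales $\nu$, either in \eqref{eq:decomp} or along the flow, with an integrable majorant. For fixed $\nu$, the difference of the integrands tends to zero by induction and the same estimates. In Lemma~\ref{lem:product}(b), the covariance of the difference tends to zero and keeps its integrable majorant. Lemma~\ref{lem:clt} applies to differences as soon as $\delta\vee\delta'\le\nu$. Dominated convergence in $\nu$ completes the proof.
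\end{proof}

\section{The remainder equation}\label{sec:remainder}

We write $u=u^{(\delta)}$, $\phi=\psi+u$ and $e=\one_{t>\delta}V(\phi)$, so that $u=Ge$. The following statement implies Theorem~\ref{th:main}(i).

\begin{thm}\label{th:remainder}
The function $u^{(\delta)}$ exists on $[0,T]$, and every moment of its supremum norm is bounded uniformly in $\delta$ and the data. Moreover, $\|u^{(\delta)}-u^{(\delta')}\|_{L^\infty([0,T]\times M)}\to0$ in probability as $\delta\vee\delta'\to0$, uniformly in the data.
\end{thm}

\subsection{Local existence and the initial layer}

Since $\xi$ has a bounded spatial covariance, $\|K_\nu(\one_{t>\delta}\xi)\|\le c\,\nu^{-1/2}$, where $c$ depends on that bound. Using \eqref{eq:sup} and $G=\int_0^1\dot G_\nu\dd\nu+GJ_1$, we see that $\psi$ is bounded on $[0,T]\times M$. For fixed $\delta>0$, the moments of its supremum are bounded uniformly in the data. The counterterms are bounded too. Picard iteration thus gives a unique solution $u$, which exists as long as it stays bounded.

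The effective force $\tF_\mu=\sum_{k\ge1}\tF^{(k)}_\mu$ of the initial value problem is defined by
\[
 \tF_\mu(\varphi)=\one_{t>\delta}V\big(\varphi+(1-J_\mu)\psi+G_\mu\tF_\mu(\varphi)\big)\;.
\]
It satisfies \eqref{eq:flow} with $\dot G_\mu F^{(0)}_\mu$ replaced by $-\d_\mu J_\mu\psi$. Fix
\[
 \alpha\in(\beta,1/q)\;,\qquad\gamma=1-(q-1)\alpha>\alpha\;,\qquad\text{an integer }k_*\ge3/\gamma\;,
\]
and put $\ell=2k_*+2$. From now on we keep only the orders $k\le k_*$ in $\tF_\mu$. Since $(1-J_\mu)\psi=G_\mu\xi$ for $t>\delta+2\mu$, we have $\tF^{(k)}_\mu=F^{(k)}_\mu$ for $t>\delta+\ell\mu$.

For functions on $[0,t]\times M$, extended by zero to negative times, set
\[
 [f]_\mu=\|K_\mu^2f\|_{\infty}\;,\qquad|\varphi|_\mu=\inf\{\|w\|_{\infty}:\varphi=K_\mu w\}\;.
\]
All our operators are causal, so the bounds below hold for every final time $t\le T$. The first norm decreases with $\mu$ and the second increases. Any slice $I_\mu$ satisfies $\|I_\mu f\|_\infty\le|I_\mu f|_\mu\lesssim[f]_\mu$.

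\begin{lem}\label{lem:pathwise}
There is a random variable $Z\ge1$, with all moments bounded uniformly in $\delta$ and the data, such that for all $\mu\le1$ and $1\le k\le k_*$,
\begin{equation}\label{eq:pathwise}
 [\psi]_\mu\le Z\mu^{-\beta-\kappa}\;,\qquad
 \big[\tF^{(k,m)}_\mu(\varphi_1,\dots,\varphi_m)\big]_\mu\le Z\mu^{\varrho(k,m)-\kappa}\prod_i|\varphi_i|_\mu\;.
\end{equation}
The differences for two parameters $\delta,\delta'$ satisfy the same bounds with a constant $Z_\Delta$, which tends to $0$ in probability as $\delta\vee\delta'\to0$, uniformly in the data.
\end{lem}
\begin{proof}
By \eqref{eq:L2} and the assumption on $v$, we have $\|\pP_s\psi\|\lesssim(s\wedge1)^{-\beta}$. So $\|K_\mu\psi\|\lesssim\mu^{-\beta}$. The first bound follows from \eqref{eq:sup} and a sum over dyadic $\mu$.

We next prove the second bound for $F$ in place of $\tF$, with $K_\mu^2F_\mu$ measured on $[0,T]\times M$. Let $W(z)$ be the $L^1$ norm, in the input variables, of the kernel of $K_\mu F^{(k,m)}_\mu(K_\mu\cdot,\dots,K_\mu\cdot)$. By Minkowski's inequality and hypercontractivity, every $L^r(\Omega)$ norm of $W(z)$ is $O(N_\mu(F^{(k,m)}_\mu))$. The operator norm in question is at most $\sup K_\mu W$. So \eqref{eq:sup} and Theorem~\ref{th:stationary} bound its moments for fixed $\mu$, and likewise for $\d_\mu F_\mu$. To take the supremum in $\mu$, write $F_\mu=F_\nu+\int_\nu^\mu\d_\tau F_\tau\dd\tau$ for $\mu\in[\nu,2\nu]$, and sum over dyadic $\nu$. This costs an arbitrarily small power.

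Now let $\vartheta_\nu(t)=\chi((t-\delta)_+/(\ell\nu))$. Omitting the indices $(k,m)$, we have
\begin{equation}\label{eq:layer}
 \tF_\mu=(1-\vartheta_\mu)F_\mu+\int_0^\mu\big(\vartheta_\nu\,\d_\nu\tF_\nu+(\d_\nu\vartheta_\nu)F_\nu\big)\dd\nu\;,
\end{equation}
because $\tF_\nu=F_\nu$ where $\vartheta_\nu<1$, and $\vartheta_\nu\tF_\nu\to0$ as $\nu\to0$. By \eqref{eq:ibp}, multiplication by a smooth cutoff in time at scale $\nu$ is bounded for $[\cdot]_\nu$. The same formula gives $[f]_\mu\lesssim(\nu/\mu)[f]_\nu$ when $f$ is supported in a time interval of length $O(\nu)$.

We use the same induction as before. By the flow equation, the integrand in \eqref{eq:layer} has size $\nu^{\varrho(k,m)-1-\kappa}$ at scale $\nu$, up to a polynomial in the constants already obtained. It is supported in $[\delta,\delta+2\ell\nu]$, so it gains a factor $\nu/\mu$ at scale $\mu$. The integral converges because $\varrho(k,m)\ge-q\beta>-1$. This proves \eqref{eq:pathwise}.

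For differences, each term of the above sums and integrals over scales tends to zero, by Theorem~\ref{th:stationary} and because the cutoffs $\vartheta_\nu$ differ by $O((\delta\vee\delta')/\nu)$. Dominated convergence gives the last claim.
\end{proof}

\subsection{A priori bounds}

We write $\nu^{b-}$ for $\nu^{b-c\kappa}$, where $c$ depends only on $q$ and $k_*$. Fix $\kappa$ so small that all these losses are much smaller than $\alpha-\beta$ and $1-q\alpha$. Let
\[
 \mu=\mu_0\wedge Z^{-1/\kappa}\;,
\]
with $\mu_0$ a small deterministic constant. For $\nu\le\mu$, both $Z$ and all implicit constants are then absorbed by $\nu^{-\kappa}$.

\begin{lem}\label{lem:apriori}
The solution exists on $[0,T]$ and satisfies $\|u\|_\infty\le\mu^{-\alpha}$ there.
\end{lem}
\begin{proof}
The supremum of $|u|$ over $[0,t]\times M$ is continuous in $t$ and vanishes at $t=0$. It thus suffices to show that if it is at most $\mu^{-\alpha}$, then it is at most $\frac12\mu^{-\alpha}$.

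Let $\varphi_\nu=J_\nu\phi$ for $\nu\le\mu$. Then $|\varphi_\nu|_\nu\le\nu^{-\alpha-}$. Since $\beta<\alpha$, \eqref{eq:pathwise} gives
\begin{equation}\label{eq:DF}
 \big[D^j\tF^{(k)}_\nu(\varphi_\nu)[w_1,\dots,w_j]\big]_\nu\le\nu^{k\gamma-1+(j-1)\alpha-}\prod_i|w_i|_\nu\;.
\end{equation}
Define the remainder $Y_\nu=e-\tF_\nu(\varphi_\nu)$. We have $\varphi_\nu+(1-J_\nu)\psi=\phi-G_\nu e$, so $Y_\nu$ is a bounded function which tends uniformly to zero as $\nu\to0$. Since $\d_\nu\varphi_\nu=\d_\nu J_\nu\psi-\dot G_\nu e$, the flow equation yields
\begin{equation}\label{eq:Y}
 \d_\nu Y_\nu=D\tF_\nu(\varphi_\nu)[\dot G_\nu Y_\nu]+E_\nu\;,\qquad
 E_\nu=\sum_{k,l\le k_*<k+l}D\tF^{(k)}_\nu(\varphi_\nu)\big[\dot G_\nu\tF^{(l)}_\nu(\varphi_\nu)\big]\;.
\end{equation}
By \eqref{eq:DF}, $[E_\nu]_\nu\le\nu^{k_*\gamma-2-\alpha-}\le1$. Therefore $[Y_\nu]_\nu\le\int_0^\nu\tau^{\gamma-1-}(1+[Y_\tau]_\tau)\dd\tau$, and Gronwall's inequality gives
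\begin{equation}\label{eq:Ybound}
 [Y_\nu]_\nu\le1\qquad\text{for }\nu\le\mu\;.
\end{equation}
It follows that $[e]_\nu\le\nu^{-q\alpha-}$, and so $\|G_\mu e\|_\infty\le\int_0^\mu\nu^{-q\alpha-}\dd\nu\le1$.

Write $e=f+f_1$, where $f=-\one_{t>\delta}\,g\varphi_\mu^q$ is the term of $\tF_\mu(\varphi_\mu)$ with $(k,m)=(1,q)$. Every other term gains a factor $\mu^{\alpha-\beta}$ or $\mu^\gamma$. Hence
\[
 \|J_\mu f_1\|_\infty\le\mu^{-q\alpha+(\alpha-\beta)-}\;.
\]
Let $y=G(f+J_\mu f_1)$. By \eqref{eq:identities}, $u-J_\mu u=G_\mu e$ and $y-J_\mu u=G_\mu f$, and both are at most $1$ in absolute value. Therefore $|\varphi_\mu-y|\le\mu^{-\beta-}$.

Wherever $|y|>\frac14\mu^{-\alpha}$ we thus have $t>\delta$ and $|\varphi_\mu|\ge\frac18\mu^{-\alpha}$, and $f+J_\mu f_1$ has the sign opposite to $y$. Lemma~\ref{lem:max} gives $|y|\le\frac14\mu^{-\alpha}$. Hence $|u|\le\frac14\mu^{-\alpha}+2\le\frac12\mu^{-\alpha}$.
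\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem~\ref{th:remainder}]
The moment bounds follow from Lemmas~\ref{lem:pathwise} and~\ref{lem:apriori}. For the second claim, use primes for the objects with parameter $\delta'$, and define $\mu$ with $Z\vee Z'$. Let $h(t)$ be the supremum of $|u-u'|$ over $[0,t]\times M$. On this time interval and for $\nu\le\mu$,
\[
 |\varphi_\nu-\varphi'_\nu|_\nu\lesssim h_\nu:=h(t)+Z_\Delta\nu^{-\alpha}\;.
\]
The bound \eqref{eq:DF} holds along the segment from $\varphi_\nu$ to $\varphi_\nu'$. Together with Lemma~\ref{lem:pathwise}, it gives
\begin{align*}
 [\tF_\nu(\varphi_\nu)-\tF'_\nu(\varphi'_\nu)]_\nu&\le\nu^{\gamma-1-}h_\nu\;,\\
 \big[(D\tF_\nu(\varphi_\nu)-D\tF'_\nu(\varphi'_\nu))[w]\big]_\nu&\le\nu^{\gamma-1+\alpha-}h_\nu|w|_\nu\;,
\end{align*}
and $[E_\nu-E_\nu']_\nu\le\nu^\alpha h_\nu$. Subtract the two equations \eqref{eq:Y} and use \eqref{eq:Ybound}. Gronwall's inequality gives $[Y_\nu-Y'_\nu]_\nu\le h(t)+Z_\Delta$. Hence $[e-e']_\nu\le\nu^{\gamma-1-}h_\nu$. Since $\gamma>\alpha$, integrating over $\nu\le\mu$ yields
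\[
 \|G_\mu(e-e')\|_\infty\le\tfrac12h(t)+Z_\Delta\;.
\]
Now $u-u'=J_\mu(u-u')+G_\mu(e-e')$, and $J_\mu$ is a contraction which involves only time lags of at least $\mu$. So $h(t)\le2h(t-\mu)+2Z_\Delta$. Iterating gives $h(T)\le2^{T/\mu+2}Z_\Delta$. As $1/\mu$ is uniformly tight, the claim follows.
\end{proof}

\section{Convergence}\label{sec:convergence}

Because the convergence as $\delta\to0$ is uniform in the data, homogenisation only has to be proved for a fixed $\delta>0$, where the equation is classical.

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
\textit{Step 1.} If $\zeta$ is bounded on $[0,T]\times M$, then \eqref{eq:L2} bounds the $L^2(\Omega)$ norm of $\int\zeta\,(\psi-\pP_\delta\psi)$ by a multiple of $\delta^{1-d/4}+\delta^{1-\beta}$, uniformly in the data. In view of (i), it therefore suffices to prove that $(\pP^n_\delta\psi_n,u_n^{(\delta)})$ converges in law for each $\delta>0$. We fix $\delta$ and omit it from the notation, as before.

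By \eqref{eq:L2},
\begin{equation}\label{eq:young}
 \|G_nf(t)\|_\infty\lesssim\int_0^\infty s^{-d/4}e^{-s/(2\Lambda)}\|f(t-s)\|_{L^2}\dd s\;,
\end{equation}
and the kernel on the right is integrable. With (L1), this shows that $G_n(g_nf_n)\to G(gf)$ in $L^2_{\rm loc}$ whenever $f_n\to f$ in $L^2(\R\times M)$.

\medskip\noindent\textit{Step 2.} By (L2) and Skorokhod's theorem, we may assume that $X_n\to X$ almost surely in $L^2_{\rm loc}$. These Gaussian fields have uniformly bounded variances, so they converge in every $L^r(\Omega\times I\times M)$ with $I$ a bounded interval. We have $C_n=\E X_n^2$ and, under (N), $\tC_n=9\,\E[X_n^{\diamond2}G_n(g_nX_n^{\diamond2})]$. By \eqref{eq:young}, the remote past contributes little to $\tC_n$, uniformly in $n$. So by Step~1 both counterterms converge locally in measure. They are also uniformly bounded.

\medskip\noindent\textit{Step 3.} Similarly, we may assume that $\psi_n\to\psi$ almost surely in $L^2([0,T]\times M)$. The supremum norms of $\psi_n$ and $u_n$ are tight, so we may work on an event where these norms, and those of $\psi$ and $u$, are bounded by a constant. Write $\one_{t>\delta}V_n=g_nB_n$. Then
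\[
 u_n-u=G_n\big[g_n\big(B_n(\psi_n+u_n)-B_n(\psi_n+u)\big)\big]
 +\Big(G_n\big[g_nB_n(\psi_n+u)\big]-G\big[gB(\psi+u)\big]\Big)\;.
\]
The second term tends to zero in $L^2$ by Steps 1 and 2. Equip $L^2([0,T]\times M)$ with the weight $e^{-\lambda t}$. For $\lambda$ large, \eqref{eq:young} and the local Lipschitz bound on $B_n$ show that the first term has norm at most half that of $u_n-u$. Thus $u_n\to u$ in probability in $L^2$, and by boundedness in every $L^r$.
\end{proof}

The next lemma is our criterion for (L1) and (L2). It allows the heat kernels to oscillate in their second variable.

\begin{lem}\label{lem:criterion}
Let $\fD_n$ and $\fD$ satisfy Assumption~\ref{as:main} with the same constants, with $g_n=g=1$, and with uniformly bounded initial conditions which converge in measure. Suppose that $p_n(t,x;s,y)=\bar p_n(t,x;s,y)\fm_n(y)$, where:
\begin{enumerate}
\item[(a)] for each $s<t$, the functions $\bar p_n(t,\cdot\,;s,\cdot)$ are uniformly bounded and converge in measure to $p(t,\cdot\,;s,\cdot)$;
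\item[(b)] the functions $\fm_n^2$ are uniformly integrable, and $\fm_n\to1$ weakly;
\item[(c)] $\|S_n^*(\fm_nw)\|_{L^2}\to\|S^*w\|_{L^2}$ for every bounded $w$.
\end{enumerate}
Then $\fD_n\to\fD$.
\end{lem}
\begin{proof}
By (a) and (b), $\iint|p_n-p\,\fm_n|^2\dd x\dd y\to0$ for each $s<t$. With (b), this gives $P^n_{t,s}w\to P_{t,s}w$ in measure for bounded $w$. Hence (L1) holds and $v_n\to v$ in measure.

The covariances of the fields in (L2) are time integrals of $(S_n^*p_n(z;s,\cdot),S_n^*p_n(z';s,\cdot))_{L^2}$ over lags of at least $\delta$. By (c), polarisation and dominated convergence, they converge in measure, and so do the variances. On each bounded time interval, the covariance operators therefore converge weakly and their traces converge. For Gaussian measures on a Hilbert space with convergent means, this implies convergence in law.
\end{proof}

\subsection{Non-divergence form operators}

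Let $\fm_\eps=\fm(\cdot/\eps)$, write $\fm_\eps(B)$ for its integral over $B$, and write the Dirichlet heat kernel of $\lL_\eps$ as $\bar p^{\,\eps}_t(x,y)\fm_\eps(y)$. We use the following known facts. The constants in (E2) and (E3) depend only on $d_0$ and the ellipticity.
\begin{itemize}
\item[(E1)] Almost surely, $e^{t\lL_\eps}w\to e^{t\lL_0}w$ in measure for $w\in C_c(\dD)$, where $\lL_0=\widehat a:\nabla^2-1$ \cite{PV82}.
\item[(E2)] The positive solution $\fm$ of $\d_i\d_j(a_{ij}\fm)=0$ on $\R^{d_0}$ is unique up to a factor. It is a doubling weight and satisfies the reverse H\"older inequality with exponent $d_0/(d_0-1)$ on all balls \cite{FS84,Esc00}.
\item[(E3)] We have $\bar p^{\,\eps}_t(x,y)\lesssim e^{-t}\,\fm_\eps(B(x,\sqrt t))^{-1}e^{-c|x-y|^2/t}$, and $\bar p^{\,\eps}$ satisfies scale-invariant interior H\"older estimates in both $x$ and $y$ \cite{KS80,Esc00}.
\end{itemize}

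\begin{proof}[Proof of Theorem~\ref{th:nondiv}]
\textit{Step 1: the bound \eqref{eq:L2}.} It suffices to consider $t\le1$. Let $B=B(x,\sqrt t)$. By (E3), the squared $L^2$ norm of the heat kernel is at most a constant times
\[
 \fm_\eps(B)^{-2}\sum_{j\ge0}e^{-c4^j}\int_{\dD\cap2^jB}\fm_\eps^2\;.
\]
If $d_0=2$, this is $O(t^{-1})$ by (E2). In that case, (E2) on large balls and the ergodic theorem also give $\langle\fm^2\rangle<\infty$.

If $d_0=3$, the ergodic theorem bounds $\fm_\eps^{\pm1}$ in $L^r_{\rm loc}$, uniformly in $\eps$. H\"older's inequality gives $\fm_\eps(B)\gtrsim|B|^{1+1/r}$ and $\int_{\dD\cap2^jB}\fm_\eps^2\lesssim|2^jB|^{1-2/r}$. So \eqref{eq:L2} holds with $d=3+12/r<16/5$, and with $\Lambda$ depending on the environment but not on $\eps$.

\medskip\noindent\textit{Step 2: the linear problem.} We check the hypotheses of Lemma~\ref{lem:criterion}. The ergodic theorem, applied to $\fm$ and to $\fm^2\one_{\fm>j}$ for $j\in\mathbf N$, gives (b). By (E3), the functions $\bar p^{\,\eps}_t$ are then uniformly bounded and locally equicontinuous. By (b) and (E1), their only limit point is the heat kernel of $\lL_0$. This is (a).

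By (b), it suffices to check (c) for $w\in C_c(\dD)$. For such $w$,
\[
 S_\delta^*(\fm_\eps w)-w\,(\Theta_{\delta/\eps}*\fm)(\cdot/\eps)\to0\quad\text{in }L^2\;.
\]
If $0<\lambda<\infty$, then $\Theta_{\delta/\eps}\to\Theta_\lambda$ in $L^1$, and the ergodic theorem gives (c) with $S=\varsigma(\lambda)\,\mathrm{id}$. By continuity in $\lambda$, one null set serves for all $\lambda$. For $\lambda=0$, approximate $\fm$ in mean square by $\Theta_{\lambda'}*\fm$ with $\lambda'$ small. For $\lambda=\infty$, use that $\|\Theta_{\delta/\eps}-\Theta_{\delta/\eps}*\Theta_{\lambda'}\|_{L^1}\to0$ for each $\lambda'$, and that $\Theta_{\lambda'}*\fm\to1$ in mean square as $\lambda'\to\infty$. Theorem~\ref{th:main}(ii) now gives the joint limits.

\medskip\noindent\textit{Step 3: the iterated limits.} For fixed $\eps$, Lemma~\ref{lem:criterion} with $\fm_n=1$ gives $\phi_{\eps,\delta}\to\phi_{\eps,0}$. The limit of $\phi_{\eps,0}$ is the case $\lambda=0$. For fixed $\delta>0$, the operator $S_\delta$ is compact, so (c) holds with $S=S_\delta$ as $\eps\to0$. Letting $\delta\to0$ afterwards gives $\varsigma=1$.

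It remains to recover $\varsigma$ from the limit $\phi$. Let $\lambda_i$ be the eigenvalues of $-\lL_0$. By Weyl's law, $\sum\lambda_i^{-1}=\infty$ and $\sum\lambda_i^{-2}<\infty$. Expand $\psi$ in eigenfunctions and recall that $u$ and $v$ are bounded. Chebyshev's inequality gives
\[
 \|\pP_\tau\phi\|^2_{L^2([1,2]\times\dD)}\Big/\sum_i\frac{e^{-2\tau\lambda_i}}{2\lambda_i}\to\varsigma^2
\]
in probability as $\tau\to0$. So the laws for different $\varsigma$ are mutually singular. Finally, $\langle\fm^2\rangle=1$ if and only if $\fm\equiv1$, which by (E2) is equivalent to $\d_i\d_ja_{ij}=0$.
\end{proof}

\subsection{Percolation clusters}

We use three facts about the unscaled walk on the infinite cluster.
\begin{itemize}
\item[(P1)] Its heat kernel is $O(t^{-d_0/2})$ on the diagonal at $x$ for $t\ge T_x$, where the variables $T_x$ have a uniform stretched exponential tail \cite{Bar04}.
\item[(P2)] The quenched invariance principle holds \cite{BB07,MP07}.
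\item[(P3)] The quenched local limit theorem holds, uniformly in the end point \cite{BH09}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th:perc}]
By the ergodic theorem, $m_\eps$ converges weakly to Lebesgue measure on $\dD$. We can therefore choose measure preserving maps $\pi_\eps:\dD\to M_\eps$ which converge to the identity in measure. We use them to regard functions and kernels on $M_\eps$ as defined on $\dD$. The lattice system then corresponds to regular data, with $S$ the conditional expectation given $\pi_\eps$.

Let $p^\eps_t$ be the heat kernel of $\Delta_\eps$ with respect to $m_\eps$. By (P1) and the Borel--Cantelli lemma, almost surely $p^\eps_t(x,x)\lesssim t^{-d_0/2}$ for all $x\in M_\eps$ and $t\ge\eps^2|\log\eps|^c$, where $c$ is a constant. For smaller $t$ we have $p^\eps_t(x,x)\le1/m_\eps(x)\lesssim\eps^{-d_0}$. Since $\int p_t^\eps(x,y)^2\dd y=p^\eps_{2t}(x,x)$, the kernel $e^{-t}p^\eps_t$ satisfies \eqref{eq:L2} for every $d>d_0$, uniformly in $\eps$.

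Conditions (b) and (c) of Lemma~\ref{lem:criterion} hold with $\fm_n=1$ and $S=\mathrm{id}$. It remains to show that $p^\eps_t$ converges in measure. Let $p^{\eps,\tau}_t$ be the kernel obtained by killing the walk only during $[0,t-\tau]$. Its value at $(x,y)$ is the expectation, for the killed walk started at $x$ and run up to time $t-\tau$, of the unkilled kernel at time $\tau$ centred at $y$. It converges to its Brownian counterpart, by (P2) applied from $x$ and (P3) applied from $y$. Indeed, by Egorov's theorem and the ergodic theorem, these two results hold uniformly over starting points outside a set of arbitrarily small density.

Finally, $p^{\eps,\tau}_t-p_t^\eps$ is non-negative, and its integral in $y$ is at most the probability of first leaving $\dD$ during $[t-\tau,t]$. By (P2), this probability tends to zero in measure as $\eps\to0$ and then $\tau\to0$. So (a) holds, and Theorem~\ref{th:main}(ii) applies.
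\end{proof}

\appendix

\section{Semi-group estimates}\label{app}

Only the first item of Assumption~\ref{as:main} is used here. With the convention $0/0=0$, define
\[
 \sh_\mu(z,z')^2=\int\frac{(k_\mu(z,z_1)-k_\mu(z',z_1))^2}{k_\mu(z,z_1)+k_\mu(z',z_1)}\dd z_1\le2\;.
\]
By Cauchy--Schwarz, for $w\ge0$,
\begin{equation}\label{eq:hell}
 \int|k_\mu(z,z_1)-k_\mu(z',z_1)|\,w(z_1)\dd z_1\le\sh_\mu(z,z')\big(K_\mu w^2(z)+K_\mu w^2(z')\big)^{1/2}\;.
\end{equation}

\begin{lem}\label{lem:entropy}
If $Q$ is an average of scale $\nu$, then
\[
 K_\mu\int Q(\cdot,{\rm d}z')\,\sh_\mu(\cdot,z')^2\lesssim\mu^{-\kappa}\,\frac\nu\mu\;.
\]
\end{lem}
\begin{proof}
By linearity, it suffices to take $Q=\pP_\nu$. Since $\sh_\mu^2\le2$, we may assume that $\nu\le\mu$.

Let $B(z_1)=\sup_zk_\mu(z,z_1)$. We first show that
\begin{equation}\label{eq:B}
 \int B(t_1,x_1)\dd x_1\lesssim\mu^{-1-d/2}\;.
\end{equation}
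For $j\in\mathbf Z$, let $B_j(z_1)=\|p(t_1+2^{j-1},\cdot\,;z_1)\|_{L^2}$. By \eqref{eq:L2} and Cauchy--Schwarz, $\int B_j\dd x_1\lesssim2^{-jd/4}$. If $2^j\le t-t_1<2^{j+1}$, then Chapman--Kolmogorov gives $p(z,z_1)\lesssim2^{-jd/4}B_j(z_1)$. So the left hand side of \eqref{eq:B} is bounded by a multiple of $\sum_j2^{-jd/2}\sup_{[2^j,2^{j+1}]}\eta_\mu$. This proves \eqref{eq:B}, since $d<4$.

Now fix $z_1$ and let $f=k_\mu(\cdot,z_1)$. Since $\eta_\mu(s-\nu)\le e^{\nu/\mu}\eta_\mu(s)$ for $s\ge\nu$, we have $\pP_\nu f\le e^{\nu/\mu}f$. For $\theta\in(0,1)$, $0<x\le B$ and $0\le y\le B$, Taylor's formula gives
\[
 \frac{(x-y)^2}{x+y}\lesssim_\theta B^\theta\big(\theta x^{1-\theta}+(1-\theta)x^{-\theta}y-y^{1-\theta}\big)\;.
\]
Take $x=f(z)$ and $y=f(z')$, and integrate. We obtain
\[
 \int\pP_\nu(z,{\rm d}z')\frac{(f(z)-f(z'))^2}{f(z)+f(z')}\lesssim B(z_1)^\theta\,\big((e^{\nu/\mu}-\pP_\nu)f^{1-\theta}\big)(z)\;.
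\]
This also holds when $f(z)=0$, since then $\pP_\nu f(z)=0$.

Apply $K_\mu=R_\mu^2R_\mu$ to both sides. The operator
\[
 R_\mu(e^{\nu/\mu}-\pP_\nu)=\frac{e^{\nu/\mu}}\mu\int_0^\nu e^{-s/\mu}\pP_s\dd s
\]
is positive and has mass at most $e\nu/\mu$. After integrating over $z_1$, the quantity to be estimated is therefore at most a constant times
\[
 \frac\nu\mu\sup_z\int B(z_1)^\theta k_\mu(z,z_1)^{1-\theta}\dd z_1
 \lesssim\frac\nu\mu\,\mu^{-\theta(1+d/2)}\int_0^\infty\eta_\mu(s)^{1-\theta}\dd s
 \lesssim\frac\nu\mu\,\mu^{-\theta d/2}\;.
\]
Here we used H\"older's inequality in $x_1$ and \eqref{eq:B}. Take $\theta=\kappa/2$.
\end{proof}

\begin{lem}\label{lem:max}
Let $f$ be bounded on $[0,T]\times M$ and zero at negative times. Let $y=Gf$ and $c\ge0$. If $f\le0$ wherever $y>c$, then $y\le c$ on $[0,T]\times M$.
\end{lem}
\begin{proof}
Suppose that $\bar y=\sup y>c$, and choose $\lambda>\|f\|_\infty/(\bar y-c)$. Then $f+\lambda y\le\lambda\bar y$ everywhere. The resolvent identity $y=\pP[e^{-\lambda s}](f+\lambda y)$ gives $y\le(1-e^{-\lambda T})\bar y$, a contradiction.
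\end{proof}

\end{document}
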